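\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\WS}{\mathcal{WS}}
\newcommand{\CR}{\mathscr{R}}
\newcommand{\CH}{\mathscr{H}}
\newcommand{\Am}{\mathscr{A}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bzeta}{\boldsymbol{\zeta}}
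\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\BK}{\mathrm{BK}}
\newcommand{\Symb}{\mathrm{Symb}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\Drig}{\mathbf{D}^\dagger_{\mathrm{rig}}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{An exact reciprocity law for Beilinson--Kato elements over the eigencurve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$, we interpolate Kato's zeta morphisms over the whole non-Eisenstein locus of the eigencurve. We prove that the Coleman power series of the zeta element attached to an overconvergent modular symbol $\Phi$ is, up to sign, the Amice transform of $\Phi\{0,\infty\}$. This removes the bad Euler factors and the unspecified unit from a theorem of Benois and B\"uy\"ukboduk, and extends it from neighborhoods of classical \'etale points to all non-classical, ramified and singular points of this locus. We deduce that the interpolated elements vanish nowhere on it. We also show that the statement fails at certain Eisenstein points.
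\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime number and let $N\geq 1$ be prime to $p$. A classical eigenform of finite slope and tame level $N$ has two $p$-adic $L$-functions. One is obtained by evaluating an overconvergent modular symbol on the path from $0$ to $\infty$, following Stevens, Pollack--Stevens \cite{PS} and Bella\"iche \cite{Be1}. The other is the image of Kato's zeta element \cite{Ka} under Perrin-Riou's logarithm.

Benois and B\"uy\"ukboduk \cite[Theorem A]{BB1} compared the two constructions in families. For $p\geq5$, they interpolate the Beilinson--Kato elements over a small neighborhood $\cX$ of a classical cuspidal point of weight at least $2$. When $\cX$ is \'etale over the weight space, they show that, for suitable auxiliary data $(j_\pm,\xi_\pm)$, the resulting function satisfies
\begin{equation}\label{eq:BB}
L_p^\pm(\cX;j_\pm,\xi_\pm)=u^\pm\,\mathcal E_N\,L_p(\cX,\Phi^\pm).
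\end{equation}
Here $L_p(\cX,\Phi^\pm)$ is the function of Bella\"iche and Stevens, $\mathcal E_N$ is the product of the Euler factors at the primes dividing $N$, and $u^\pm$ is an unspecified unit.

The purpose of this article is to replace \eqref{eq:BB} by an exact identity that holds globally on the eigencurve. It requires no hypothesis on $p$, the weight, the residual representation or the local geometry.

\subsection{Set up}\label{ss:setup}
Fix a finite extension $E$ of $\Qp$, to be enlarged when convenient, and embeddings of $\overline\QQ$ into $\CC$ and $\CC_p$. Put $\zeta_{p^n}=e^{2\pi i/p^n}$ and $\bzeta=(\zeta_{p^n})_n\in\Zp(1)$. Let $\Gamma=\mathrm{Gal}(\QQ(\mu_{p^\infty})/\QQ)=\{\sigma_a: a\in\Zp^\times\}$ and $\Gamma_p=\Gamma_1(N)\cap\Gamma_0(p)$.

Let $\WS$ be the weight space over $E$. The integer $k$ stands for the character $z\mapsto z^k$ and corresponds to forms of weight $k+2$. Let $\cW=\mathrm{Spm}(R)\subset\WS$ be a connected open affinoid, with universal character $\kappa_\cW$. We write $\DD(\cW)$ for the $R$-valued locally analytic distributions on $\Zp$, and $[z]$ for the Dirac distribution at $z$. A matrix $g=\sm abcd\in M_2(\Zp)$ with $p\mid c$, $p\nmid d$ and $\det g\ne0$ acts by $g[z]=\kappa_\cW(cz+d)[gz]$. Let $\Delta_0\subset\Delta=\ZZ[\mathbb P^1(\QQ)]$ be the group of divisors of degree zero, and put $\{r,r'\}=(r')-(r)$. On $\Symb(\DD(\cW))=\Hom_{\Gamma_p}(\Delta_0,\DD(\cW))$ we have the involution $\iota=\sm{-1}001$ and the Hecke operators, in particular
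\begin{equation}\label{eq:Up}
(U_p\Phi)\{r,r'\}=\sum_{a=0}^{p-1}\beta_a\Phi\{\beta_a^{-1}r,\beta_a^{-1}r'\},\qquad \beta_a=\sm pa01 .
\end{equation}

Let $\cC$ be the eigencurve of tame level $N$. A point $x$ is \emph{Eisenstein} if the attached semisimple Galois representation $\rho_x$ is reducible over $\overline\QQ_p$. Let $\cC^\circ$ be the complement of the Eisenstein points; it is the cuspidal eigencurve with a discrete set removed. If $\cW$ is adapted to a slope $\nu$, let $\cC_{\cW,\nu}$ be the part of $\cC$ over $\cW$ of slope at most $\nu$. A \emph{chart} is a union $\cX$ of connected components of some $\cC_{\cW,\nu}$. We call it \emph{classical} if $\cW$ contains an integer.

A chart cuts out a direct summand $M_\cX=M_\cX^+\oplus M_\cX^-$ of $\Symb(\DD(\cW))$, where the signs refer to $\iota$. This is a finite projective $R$-module, which need not be locally free over $\cO_\cX$. \'Etale cohomology equips it with a Galois action (\S\ref{ss:etale}). For each integer $k\ge0$ in $\cW$ and $\cX\subset\cC^\circ$, there is a specialization map $\mathrm{sp}_k:M_\cX\to\VV_k$ to classical cuspidal cohomology. On $\VV_k$ one has Kato's zeta morphism $\bz_k:\VV_k\to H^1_\Iw(\VV_k)$, which omits no Euler factor away from $p$ (Theorem~\ref{thm:kato}).

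Let $\CR_R\supset\CR_R^+$ be the Robba ring over $R$ in the variable $\pi$ and its subring of power series, with the usual operators $\varphi,\psi$, and put $t=\log(1+\pi)$. We identify the distribution algebra $\CH_R(\Gamma)$ with $(\CR_R^+)^{\psi=0}$ and set
\[
\Am(\Phi)=\int_{\Zp}(1+\pi)^z\,d\Phi\{0,\infty\}(z),\qquad L_p(\Phi)=(1-\varphi\psi)\Am(\Phi)\in\CH_R(\Gamma).
\]
Thus $L_p(\Phi)$ is the $p$-adic $L$-function of Stevens. Put $M_\cX^*=\Hom_R(M_\cX,R)$. Every $\eta\in\Drig(M_\cX^*)^\Gamma$ defines a Coleman power series map
\[
H^1_\Iw(M_\cX)\longrightarrow H^1_\Iw(\Qp,M_\cX)\longrightarrow\Drig(M_\cX)^{\psi=1}\xrightarrow{\ \eta\ }\CR_R ,
\]
which we also denote by $\eta$; see \cite[\S4.4]{KPX} for the middle arrow. Perrin-Riou's logarithm in the direction $\eta$ is $\Log_\eta=(1-\varphi\psi)\circ\eta$. In \S\ref{ss:period} we construct a canonical such element $\eta_\cX$ from the Tate curve. Its definition involves neither zeta elements nor $L$-values.

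\subsection{Main results}

\begin{thmx}\label{thmA}
Let $p$ be any prime, and let $\cX$ range over the charts contained in $\cC^\circ$.
\begin{itemize}
\item[i)] There is a unique system of Hecke equivariant $R$-linear maps
\[
\bz_\cX:M_\cX\longrightarrow H^1_\Iw(M_\cX),
\]
compatible with restriction to smaller charts, such that $\mathrm{sp}_k\circ\bz_\cX=\bz_k\circ\mathrm{sp}_k$ for all integers $k\geq0$ in $\cW$.
\item[ii)] For $\epsilon\in\{\pm1\}$ and every $\Phi\in M_\cX^\epsilon$ we have
\[
\eta_\cX(\bz_\cX(\Phi))=\pm\Am(\Phi),\qquad\text{and hence}\qquad \Log_{\eta_\cX}(\bz_\cX(\Phi))=\pm L_p(\Phi).
\]
The sign depends only on $\epsilon$ and on the connected component of $\WS$ containing $\cW$.
\end{itemize}
\end{thmx}

Since the identity contains no unknown factor, it can be specialized at any point. This gives global versions of parts (ii.a) and (ii.d) of \cite[Theorem A]{BB1}.

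\begin{thmx}\label{thmB}
Let $x\in\cC^\circ(E)$ be any point, of weight $\kappa$, and let $\cX\subset\cC^\circ$ be a chart containing $x$.
\begin{itemize}
\item[i)] The fibre $M_{\cX,\kappa}$ contains eigensymbols of both signs belonging to $x$. For every non-zero eigensymbol $\Phi$ belonging to $x$, we have $\Log_{\eta_\cX}(\bz_\cX(\Phi))\neq0$. The specialization $M_{\cX,\kappa}\to H^1_\Iw(M_{\cX,\kappa})$ of $\bz_\cX$ is injective.
\item[ii)] Suppose that $x$ is a smooth point of $\cC$ on an $N$-new component, of arbitrary weight and ramification index, and that $\cX$ is small enough. Then $M^\pm_\cX$ and $\Drig(M^*_\cX)^\Gamma$ are free of rank one over $\cO_\cX$, and $\eta_\cX$ generates the latter. For any generators $\Phi^\pm$ and $\eta=u\,\eta_\cX$, the two-variable function attached to $\bz_\cX(\Phi^\pm)$ and $\eta$ is, up to sign, $u\,L_p(\cX,\Phi^\pm)$.
\end{itemize}
\end{thmx}

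\begin{remark}
For Hida families, zeta morphisms and reciprocity laws are due to Ochiai \cite{Oc} and Fukaya--Kato \cite{FK}. In finite slope, results close to \eqref{eq:BB} were obtained by Hansen \cite{Ha1} and Wang \cite{Wa}, and \cite{BB2} treats $\theta$-critical classical points of ramification index $2$. For odd $p$, Hansen constructed unnormalized classes over the whole eigencurve, and \S\ref{ss:big} follows his construction. Theorem~\ref{thmA}(i) supplies over $\cC^\circ$ the morphism predicted in \cite[Conjecture 1.3.1]{Ha1}.

Nakamura \cite{Na} and Colmez--Wang \cite{CW} construct zeta morphisms over deformation rings and big Hecke algebras, and \cite{CW} identifies them with the symbol $\{0,\infty\}$ on completed cohomology. These are the closest precedents for Theorem~\ref{thmA}. Their results in families rest on the $p$-adic Langlands correspondence and assume that the residual representation is absolutely irreducible. We use neither. The idea of restricting cohomology classes to the disc around the cusp $\infty$ is taken from \cite{CW}.

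The existence of crystalline periods in families goes back to Kisin \cite{Ki}; see also \cite{KPX}. Near non-critical classical points, Loeffler--Zerbes \cite[Theorem 6.4.1]{LZ} normalize them by means of \cite{AIS}.
\end{remark}

\subsubsection{Eisenstein points}
One would like Theorem~\ref{thmA} to hold at every point of the cuspidal eigencurve. It does not, but a weaker statement survives. For an arbitrary chart $\cX$, let $H_\cX$ be the corresponding summand of $H^1(\Gamma_p,\DD(\cW))$. Let $\overline H_\cX$ be its quotient by the elements that vanish on $\cX\cap\cC^\circ$.

\begin{thmx}\label{thmC}
\begin{itemize}
\item[i)] Let $\cX$ be any chart and $\Phi\in M_\cX$. There is an element $s$ of the group ring of $\Gamma$ over the Hecke algebra, acting injectively on $\overline H_{\cX,\kappa}[[\Gamma]]$ for every $\kappa\in\cW$, such that $s\,\bz(\Phi)$ extends from $\cX\cap\cC^\circ$ to a class in $H^1_\Iw(\overline H_\cX)$. One may take $s=1$ if no $\rho_x$ with $x\in\cX$ contains a character of $\Gamma$.
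\item[ii)] Let $p$ and $N$ be arbitrary and let $k\geq2$ be even. Let $\cX$ be a small chart around the critical $p$-stabilization of the Eisenstein series of level one and weight $k+2$. Then there is a $\Phi\in M^+_\cX$ such that $\bz(\Phi)$ does not extend to a class in $H^1_\Iw(M_\cX)$.
\end{itemize}
\end{thmx}

\begin{remark}
We do not decide whether $s=1$ is always possible in (i). The non-vanishing in Theorem~\ref{thmB} is proved for each sign, as in \cite{BB1}, and not for each power of the Teichm\"uller character. We treat only the tower $\QQ(\mu_{p^\infty})$, which is the one that enters \eqref{eq:BB}. The sign in Theorem~\ref{thmA} depends on orientation conventions, and we do not compute it.
\end{remark}

\subsubsection{Layout}
In \S\ref{sec:lin} we prove two lemmas that allow us to divide Iwasawa classes. Section~\ref{sec:kummer} contains a local construction on the Tate curve, from which $\eta_\cX$ is obtained in \S\ref{sec:eigen}. Theorem~\ref{thmA}(i) is proved in \S\ref{sec:BK}, and Theorems~\ref{thmA}(ii) and \ref{thmB} in \S\ref{sec:L}. Theorem~\ref{thmC} is proved in Appendix~\ref{app}.

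\section{Linear algebra}\label{sec:lin}

Let $G$ be the Galois group of the maximal extension of $\QQ$ unramified outside $Np\infty$, and let $G'=\ker(G\to\Gamma)$. In this section $R$ is as in \S\ref{ss:setup}, hence a Dedekind domain, or is a finite extension of $E$. Let $M$ be a finite projective $R$-module with a continuous action of $G$. For a stable $R^\circ$-lattice $M^\circ$ we put
\[
M[[\Gamma]]=M^\circ[[\Gamma]][1/p],\qquad H^1_\Iw(M)=H^1(G,M^\circ[[\Gamma]])[1/p],
\]
where $G$ acts on the group ring by the inverse of the tautological character.

\subsection{Normalized cocycles}

\begin{lemma}\label{lem:norm}
Suppose that no Jordan--H\"older factor of any fibre $M_\kappa$ factors through $\Gamma$. Then there are finitely many $r_i\in R$ and $g_i\in G'$ such that $\sum r_i(g_i-1)$ is the identity on $M$. Every class in $H^1_\Iw(M)$ is represented by a unique cocycle $c$ with $\sum r_ic(g_i)=0$.
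\end{lemma}

\begin{proof}
Since $G'$ is normal, the trivial representation of $G'$ is not a subquotient of any $M_\kappa$. Let $\mathcal B\supset I$ be the images in $\End_R(M)$ of $R[G']$ and of its augmentation ideal. If $I\neq\mathcal B$, then some residue field $E_\kappa$ of $R$, with trivial $G'$-action, is a $\mathcal B$-module. The kernel of $\mathcal B\otimes_RE_\kappa\to\End(M_\kappa)$ is a nil ideal by the Cayley--Hamilton theorem. Hence every simple $\mathcal B\otimes_RE_\kappa$-module occurs in $M_\kappa$, a contradiction. So $1\in I$.

If $c$ is the coboundary of $m\in M[[\Gamma]]$, then $\sum r_ic(g_i)=m$. This gives the last assertion.
\end{proof}

We call this cocycle \emph{normalized}. Once the $r_i$ and $g_i$ are fixed, its formation commutes with base change, with the action of $\Gamma$, and with $R[G]$-linear endomorphisms of $M$.

\subsection{Division}
Let $K\subset M$ be a compact $\Zp$-submodule that generates $M$ over $R$. Let $\mathcal T$ be a commutative $\Zp$-algebra of $R[G]$-linear endomorphisms of $M$ preserving $K$. We call $s\in\mathcal T[\Gamma]$ \emph{admissible} if, up to $\Zp^\times$, it is a product of elements $1+b_1\sigma+\dots+b_n\sigma^n$ with $b_i\in\mathcal T$ and $\sigma\in\Gamma$ of infinite order.

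\begin{lemma}\label{lem:div}
Let $s$ be admissible. Then $s$ is injective on $M[[\Gamma]]$, and $M[[\Gamma]]/s$ is a finite projective $R$-module whose formation commutes with base change. Under the hypothesis of Lemma~\ref{lem:norm}, $s$ is injective on $H^1_\Iw(M)$, and a class is divisible by $s$ if and only if the values of its normalized cocycle vanish in $M[[\Gamma]]/s$.
\end{lemma}

\begin{proof}
We may assume that $\mathcal T$ is closed. Evaluation on finitely many generators of $M$ lying in $K$ shows that $\mathcal T$ is compact. It is therefore a product of profinite local rings, finite in number because $M$ has finite rank. We may treat one factor at a time.

Decompose $M[[\Gamma]]$ under the torsion subgroup of $\Gamma$ into copies of $M[[X]]$. An element $\sigma$ of infinite order becomes $\omega(1+X)^a$, with $\omega$ a root of unity and $a\neq0$. Its reduction is a non-constant power series, hence transcendental over the residue field of $\mathcal T$. So $s$ has non-zero reduction. By Weierstrass preparation it is a unit of $\mathcal T[[X]]$ times a distinguished polynomial, of degree $d$ say. Weierstrass division, applied to the lattice $R^\circ K$ modulo each power of $p$, gives a topological decomposition
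\[
M[[X]]=sM[[X]]\oplus\bigoplus_{i<d}MX^i ,
\]
compatible with base change. The assertions on $H^1_\Iw(M)$ follow on dividing normalized cocycles value by value.
\end{proof}

\section{Kummer theory on the Tate curve}\label{sec:kummer}

\subsection{Witt vectors}
Write $\cO=\cO_{\CC_p}$ and $\Ainf=W(\cO^\flat)$, and let $\theta:\Ainf\to\cO$ be Fontaine's map. Embed $\Omega=\Zp[[\pi]]=\Zp[[\Zp(1)]]$ in $\Ainf$ by $1+\pi=[\bzeta]$. Put
\[
\pi_1=\varphi^{-1}(\pi),\qquad\omega_r=\varphi^r(\pi),\qquad\Omega_{r,m}=\Omega/(\omega_r,p^m).
\]
By \cite[\S\S3.1--3.3]{BMS}, there are surjective ring maps $\theta_r:\Ainf\to W_r(\cO)$ with $\theta_r([x])=[x^\sharp]$ and kernel generated by $\pi/\varphi^{-r}(\pi)$. They commute with truncation, and $F\theta_{r+1}=\theta_r\varphi$. Therefore $\vartheta_r=\theta_{r+1}\varphi^{-r}$ satisfies
\begin{equation}\label{eq:witt}
\vartheta_r:\Ainf/(\omega_r/\pi_1)\xrightarrow{\ \sim\ }W_{r+1}(\cO),\qquad \vartheta_r(1+\pi)=[\zeta_{p^r}],\qquad F\vartheta_{r+1}=\vartheta_r ,
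\end{equation}
and the truncation of $\vartheta_{r+1}$ is $\vartheta_r\varphi^{-1}$.

We view $W_{r+1}(\cO)$ as a quotient of the ring of big Witt vectors $1+q\cO[[q]]$, with $[a]=(1-aq)^{-1}$. In these terms
\begin{equation}\label{eq:big}
([a]f)(q)=f(aq),\qquad (Vf)(q)=f(q^p),\qquad (VFf)(q)=\prod_{\zeta^p=1}f(\zeta q).
\end{equation}

\subsection{The period map}
Let $S=\mathrm{Spec}\big(\Zp[[q]][1/pq]\otimes_{\Qp}\overline\QQ_p\big)$. Let $S_r\to S$ be the cover obtained by adjoining $q_r=q^{1/p^r}$. Then $\mathscr P=\varprojlim S_r$ is a $\Zp(1)$-torsor over $S$.

Call an $\Omega$-module $Q$ \emph{discrete} if it is the union of its finite submodules. Such a module defines an \'etale sheaf $\cF(Q)=Q\otimes_\Omega\Zp[[\mathscr P]]$ on $S$, and we put $\mathsf H(Q)=H^1(S,\cF(Q)(1))$. Thus $\mathsf H(\Omega_{r,m})=H^1(S_r,\mu_{p^m})$. We normalize the action of $\Omega$ on $\Zp[[\mathscr P]]$ so that $1+\pi$ acts on this group by the substitution $q_r\mapsto\zeta_{p^r}q_r$.

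Let $\varphi^*Q=\Omega\otimes_{\varphi,\Omega}Q$. The substitution $q\mapsto q_1$ identifies $S$ with $S_1$, and the direct image of $\cF(Q)$ under $S\cong S_1\to S$ is $\cF(\varphi^*Q)$. This defines a natural map $U:\mathsf H(Q)\to\mathsf H(\varphi^*Q)$.

\begin{proposition}\label{prop:kummer}
There are $\Omega$-linear maps $\eta_Q:\mathsf H(Q)\to\pi_1^{-1}\Ainf\otimes_\Omega Q$, natural in the discrete module $Q$, with the following properties.
\begin{itemize}
\item[i)] If $G_{\Qp}$ acts semilinearly on $Q$, then $\eta_Q$ is equivariant.
\item[ii)] We have $\eta_{\varphi^*Q}\circ U=\varphi\circ\eta_Q$ in $\pi^{-1}\Ainf\otimes_\Omega\varphi^*Q$.
\item[iii)] For $Q=\Omega_{0,m}=\ZZ/p^m$, the map $\theta\circ\eta_Q$ sends the Kummer class of a unit $f$ to the class of the coefficient of $q$ in $qf'/f$.
\end{itemize}
\end{proposition}

\begin{proof}
For $L/\Qp$ finite, the ring $\cO_L[[q_r]][1/pq_r]$ is factorial, with unit group $L^\times\times q_r^\ZZ\times(1+q_r\cO_L[[q_r]])$. Hence $H^1(S_r,\mu_{p^m})$ is the group of units of $S_r$ modulo $p^m$-th powers. Projecting to the third factor and using \eqref{eq:witt}, we obtain
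\[
\eta_{r,m}:\mathsf H(\Omega_{r,m})\longrightarrow W_{r+1}(\cO)/p^m\cong\Ainf/(\omega_r/\pi_1,p^m)\longrightarrow\pi_1^{-1}\Ainf\otimes_\Omega\Omega_{r,m}.
\]
This map is $\Omega$-linear by \eqref{eq:big}, and it is Galois equivariant.

The sequence $(p,\pi)$ is regular on $\Ainf$, so $Q\mapsto\pi_1^{-1}\Ainf\otimes_\Omega Q$ is exact on discrete modules. The ring $\Omega_{r,m}$ is self-injective. Every finite $\Omega_{r,m}$-module $Q$ thus fits in an exact sequence $0\to Q\to J^0\to J^1$ with $J^i$ finite free. By exactness, the map that $\eta_{r,m}$ defines for $J^0$ carries the image of $\mathsf H(Q)$ into $\pi_1^{-1}\Ainf\otimes Q$. This defines $\eta_Q$. It is natural and independent of the sequence because the $J^i$ are injective.

To see that $\eta_Q$ does not depend on $(r,m)$, it suffices to check compatibility with the two embeddings
\[
\Omega_{r,m}\xrightarrow{\ p\ }\Omega_{r,m+1},\qquad \Omega_{r,m}\xrightarrow{\ \omega_{r+1}/\omega_r\ }\Omega_{r+1,m}.
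\]
On units, the first induces $f\mapsto f^p$, which is multiplication by $p$ on Witt vectors. The second induces $f(q_r)\mapsto f(q_{r+1}^p)$, which is $V$. By \eqref{eq:witt} and \eqref{eq:big},
\[
V\vartheta_r(x)=VF\vartheta_{r+1}(x)=\Big(\sum_{\zeta^p=1}[\zeta]\Big)\vartheta_{r+1}(x)=\vartheta_{r+1}\Big(\frac{\omega_{r+1}}{\omega_r}\,x\Big),
\]
as required. We extend $\eta_Q$ to all discrete modules by taking direct limits.

Part (iii) is the definition for $r=0$. Parts (i) and (ii) assert the equality of two natural transformations from $\mathsf H$ to an exact functor; in (i), one twists $Q$ by a Galois element in place of $\varphi$. They may therefore be checked for $Q=\Omega_{r,m}$, where (i) is clear. There $U$ sends $f(q_r)$ to $f(q_{r+1})$. If $\vartheta_r(x)$ and $\vartheta_{r+1}(x')$ are the images of the same series $f$, then truncation gives $\vartheta_r(\varphi^{-1}x')=\vartheta_r(x)$. So $x'\equiv\varphi(x)$ modulo $\omega_{r+1}/\pi$, which is (ii).
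\end{proof}

\section{The eigencurve and its crystalline period}\label{sec:eigen}

\subsection{Overconvergent \'etale cohomology}\label{ss:etale}
Let $Y/\QQ$ classify elliptic curves $\mathscr E$ with an embedding of $\mu_N$ and a subgroup $C$ of order $p$. For small $N$ it is a Deligne--Mumford stack, which is harmless as $p$ is eventually inverted. We uniformize $Y(\CC)$ by $\tau\mapsto(\CC^\times/q^\ZZ,\mu_N,\mu_p)$ with $q=e^{2\pi i\tau}$.

Let $T=T_p\mathscr E$, and let $T^\circ\subset T$ consist of the vectors whose reduction is not in $C$. Write $(x,y)$ for the lattice vector $y\tau-x$. Then $T^\circ=\Zp\times\Zp^\times$, and $[(x,y)]\mapsto\kappa_\cW(y)[x/y]$ defines an equivariant map from the measures $\Zp[[T^\circ]]$ to $\DD(\cW)$. In weight $k\geq 0$, the map $\mathrm{sp}_k$ is induced by $[v]\mapsto v^k\in\Sym^kT$. In other words, it restricts distributions to polynomials of degree at most $k$.

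For $h$ large, let $\DD_h$ be the closed $R$-span of the Dirac distributions in the Banach dual of the functions that are analytic on cosets of $p^h\Zp$. By Amice's theorem, its unit ball is
\[
\DD_h^\circ=R^\circ\widehat\otimes\,\Omega_h,\qquad \Omega_h=\widehat{\bigoplus}_{n\geq0}\,\Zp\,\frac{\pi^n}{\lfloor n/p^h\rfloor!}.
\]
The Iwahori group acts on $\DD_h^\circ/p^m$ with open stabilizers, so this module defines an \'etale sheaf on $Y$. The finite slope summands of $H^1(\Gamma_p,\DD(\cW))$ coincide with those of
\[
\Big(\varprojlim_m H^1_{\text{\'et}}\big(Y_{\overline\QQ},\DD^\circ_h/p^m(1)\big)\Big)[1/p],
\]
where the twist is trivialized by $\bzeta$. This gives $H_\cX$ a continuous action of $G$ commuting with the Hecke operators. Cohomology with compact support does the same for $M_\cX$. See \cite[\S3]{AIS} and \cite[\S6.3]{BB1}; the construction is the same for all $p$ and $\cW$. Since $H^2(\Gamma_p,-)$ vanishes on $\QQ$-vector spaces, the fibre $H_{\cX,\kappa}$ is a summand of $H^1(\Gamma_p,\DD_\kappa)$, where $\DD_\kappa$ is the module of distributions of weight $\kappa$.

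\subsection{Analytic continuation}
We take $\cC$ to be the eigencurve for the action of $U_p$, the diamond operators and the $T_\ell$ with $\ell\nmid Np$ on $\Symb$ and $H^1$. We use the following standard facts \cite{Be1,Be2,Ha2}.
\begin{itemize}
\item The curve $\cC$ is reduced and carries a two-dimensional pseudorepresentation $(\mathrm{tr},\det)$ of $G$.
\item The $\cC_{\cW,\nu}$ cover $\cC$ admissibly, and the charts form a basis of neighborhoods of each point. The $M_\cX$ form a coherent sheaf.
\item The image of an irreducible component of $\cC$ is Zariski open in a component of $\WS$.
\item If $k+1>\nu$, specialization is an isomorphism from the slope $\leq\nu$ part of overconvergent cohomology of weight $k$ onto that of classical cohomology.
\end{itemize}
The non-Eisenstein components of a chart contain only finitely many Eisenstein points. It follows that the charts contained in $\cC^\circ$ cover it admissibly.

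Call a property of charts in $\cC^\circ$ \emph{analytic} if, for each such $\cX$, there is a collection of elements of finite $\cO_\cX$-modules without $R$-torsion such that a chart $\cX'\subset\cX$ has the property exactly when all these elements restrict to zero on $\cX'$.

\begin{lemma}\label{lem:cont}
\begin{itemize}
\item[i)] For an analytic property, there is a union $Z$ of irreducible components of $\cC^\circ$ such that a chart has the property if and only if it does not meet $Z$.
\item[ii)] Any two irreducible components of $\cC^\circ$ over the same component of $\WS$ meet a common classical chart contained in $\cC^\circ$.
\end{itemize}
In particular, an analytic property that holds for all classical charts in $\cC^\circ$ holds for all charts in $\cC^\circ$.
\end{lemma}

\begin{proof}
i) Let $Z$ be the set of points that lie in no chart with the property. Then $Z\cap\cX$ is the union of the supports of the given elements. As there is no $R$-torsion, it is a union of irreducible components of $\cX$. Hence $Z$ is a closed analytic subset of $\cC^\circ$ of pure dimension one.

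ii) A non-empty Zariski open subset of a component of $\WS$ omits only finitely many of its integers. So the closures of our two components meet a common classical chart $\cC_{\cW,\nu}$. Each irreducible component of this chart surjects onto $\cW$. Choose an integer in $\cW$ over which the non-Eisenstein components have no Eisenstein point, and restrict these components to a small disc around it.
\end{proof}

On a classical chart, $\cW$ contains infinitely many positive integers. An element of a finite projective $R$-module that vanishes at infinitely many of them is zero. We shall use this without comment.

\begin{lemma}\label{lem:noneis}
If $\cX\subset\cC^\circ$, then $M_\cX\to H_\cX$ is an isomorphism and $M_\cX$ satisfies the hypothesis of Lemma~\ref{lem:norm}.
\end{lemma}

\begin{proof}
Poincar\'e duality identifies $H^1(\Gamma_p,\DD_h)$ with $(\Delta_0\otimes\DD_h)_{\Gamma_p}$. The kernel and cokernel of $M_\cX\to H_\cX$ are subquotients of the finite slope parts of the boundary terms $\Hom_{\Gamma_p}(\Delta,\DD_h)$ and $(\Delta\otimes\DD_h)_{\Gamma_p}$.

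If $\ell\equiv1\bmod Np^n$, the $\ell+1$ matrices defining $T_\ell$ can be chosen to fix a given cusp and to be congruent to $1$ modulo $Np^n$. So $T_\ell$ tends to $2$ on these finite slope parts as $n\to\infty$. At a point $x$ in their support, Chebotarev's theorem gives $\mathrm{tr}\,\rho_x=2$ on the Galois group of $\QQ(\mu_{Np^\infty})$. Then $\rho_x$ is abelian and $x\notin\cC^\circ$. This proves the first assertion.

The Eichler--Shimura relation in classical weights and Lemma~\ref{lem:cont} give
\begin{equation}\label{eq:CH}
g^2-\mathrm{tr}(g)\,g+\det(g)=0\quad\text{on }M_\cX,\qquad g\in G.
\end{equation}
So a character occurring in a fibre of $M_\cX$, after extension of scalars, would be a constituent of some $\rho_x$. There is no such character.
\end{proof}

\subsection{The crystalline period}\label{ss:period}
Let $\VV_k$ be the cuspidal summand of $H^1(Y_{\overline\QQ},\Sym^kT)(1)\otimes E$. We identify a cusp form $f$ with the differential $f(q)\,(du/u)^k\,dq/q$, where $u$ is the coordinate on the Tate curve. The de Rham comparison isomorphism then gives $\mathrm{Fil}^0\mathbf D_{\rm dR}(\VV_k)=S_{k+2}(\Gamma_p,E)$.

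We recall its graded form, due to Faltings \cite{Fa}; see also \cite[\S4.1]{RC}. The Hodge--Tate map $T\to\omega\otimes\widehat\cO$ induces
\[
\mathrm{HT}:H^1(Y_{\CC_p},\Sym^kT)(1)\otimes\CC_p\longrightarrow H^1_{\text{pro\'et}}(Y^{\rm an}_{\CC_p},\omega^k\otimes\widehat\cO(1))\longrightarrow H^0(Y^{\rm an}_{\CC_p},\omega^k\otimes\Omega^1_Y),
\]
and $\mathrm{HT}$ sends the reduction modulo $t$ of $f\in\mathrm{Fil}^0\mathbf D_{\rm dR}(\VV_k)$ to $\pm f$. The second arrow is local on $Y^{\rm an}$. It comes from the isomorphism that sends the Kummer class of a unit to its logarithmic differential \cite[Proposition 3.23 and Lemma 3.24]{Sch}. The signs in this subsection depend at most on $k$.

\begin{proposition}\label{prop:period}
For every chart $\cX$ there is a canonical $\eta_\cX\in\Drig(M_\cX^*)^\Gamma$, compatible with restriction, with the following properties.
\begin{itemize}
\item[i)] We have $\varphi(\eta_\cX)=\eta_\cX\circ U_p$.
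\item[ii)] Let $k\geq0$ be an integer in $\cW$. Then $\theta(\eta_\cX):M_{\cX,k}\to E\otimes\CC_p$ is the composite of the specialization to $H^1(\Gamma_p,\Sym^kT)\otimes E$ with $\pm a_1\circ\mathrm{HT}$, where $a_1$ is the first Fourier coefficient.
\end{itemize}
In particular, if $\cX\subset\cC^\circ$ and $k+1>\nu$, then $\langle\eta_\cX,f\rangle=\pm a_1(f)$ for all $f\in\mathrm{Fil}^0\mathbf D_{\rm dR}(M_{\cX,k})$.
\end{proposition}

\begin{proof}
The Tate curve $(\mathbb G_m/q^\ZZ,\mu_N,\mu_p)$ defines a $G_{\Qp}$-equivariant map $S\to Y_{\overline\QQ_p}$. Over $S$ there is an exact sequence $0\to\Zp(1)\to T\to\Zp\to0$. The fibre over $1$ is $\mathscr P$, and $T^\circ=\Zp^\times\times\mathscr P$. So $\DD_h^\circ/p^m$ pulls back to $\cF(Q_m)$ with $Q_m=R^\circ\otimes\Omega_h/p^m$. Here Galois acts in the usual way on $\Omega_h$ and trivially on $R^\circ$.

Since $\pi$ has divided powers in $A_{\rm cris}\subset A_{\max}$, the inclusion $\Omega\subset\Ainf$ extends to a continuous map $\Omega_h\to A_{\max}$, which commutes with $\varphi$ and $G_{\Qp}$. We restrict classes to $S$, apply $\eta_{Q_m}$ and pass to the limit. This gives an $R[G_{\Qp}]$-linear map
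\[
\eta:M_\cX\longrightarrow H_\cX\longrightarrow\pi_1^{-1}\big(R\,\widehat\otimes\,B^+_{\max}\big).
\]

The subgroups of order $p$ of the Tate curve other than $\mu_p$ are generated by the $p$-th roots of $q$. Hence the correspondence $U_p$ restricts over $S$ to $S\cong S_1\to S$. On coefficients it acts through the isogeny $\mathbb G_m/q_1^\ZZ\to\mathbb G_m/q^\ZZ$, $u\mapsto u^p$, which is the matrix $\beta_a$ in \eqref{eq:Up}. This isogeny regards a system of roots of $q_1$ as a system of roots of $q$. So $U_p$ restricts to the map $U$ of \S\ref{sec:kummer}, followed by the map induced by the linearization $\varphi^*Q_m\to Q_m$ of $\varphi$. Proposition~\ref{prop:kummer}(ii) now gives $\eta\circ U_p=\varphi\circ\eta$.

As $\pi_1$ divides $t$ in $B_{\max}^+$, we have $\eta\in\mathbf D_{\rm cris}(M_\cX^*)$. By Bellovin's theorem \cite[Theorem 1.1.1]{Blv}, $\mathbf D_{\rm cris}(V)=\Drig(V)[1/t]^\Gamma$ for every representation $V$ over an affinoid algebra. Write $\eta=t^{-i}\eta_0$ with $\eta_0\in\Drig(M_\cX^*)$. The element $\varphi^{-n}(\eta)=\eta\circ U_p^{-n}$ has coefficients in $B^+_{\rm dR}$, where $\pi_1$ is a unit. If $i>0$, then $\eta_0$ vanishes at $\pi=\zeta_{p^n}-1$ for all large $n$, so it is divisible by $t$. Hence we may take $i=0$. We put $\eta_\cX=\eta$.

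It remains to prove (ii). The map $\theta$ restricts to the total mass on $\Omega_h$. In weight $k$, the total mass is the specialization to $\Sym^kT$ followed by the $k$-th power of $T\to\Zp$. By naturality and Proposition~\ref{prop:kummer}(iii), $\theta\circ\eta$ sends a class to $a_1$ of the logarithmic differential of the resulting Kummer class on $S$. On the Tate curve, the Hodge--Tate map is $T\to\Zp$ multiplied by $\pm du/u$. Restricting to the annulus $|q|=|p|$, we see that $\pm a_1\circ\mathrm{HT}$ is computed in the same way.
\end{proof}

\section{Interpolation of Beilinson--Kato elements}\label{sec:BK}

\subsection{Kato's zeta morphism}
We regard elements of $\VV_k$ as cuspidal modular symbols with values in the dual of the polynomials of degree at most $k$. For $f\in S_{k+2}(\Gamma_p,\CC)$ put
\[
\phi_f\{r,r'\}(P)=\int_r^{r'}f(\tau)P(\tau)\,d\tau,\qquad \phi_f^\epsilon=\tfrac12(\phi_f+\epsilon\,\iota\phi_f).
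\]
By the Eichler--Shimura isomorphism, every rational cuspidal symbol of sign $\epsilon$ equals $\phi^\epsilon_f$ for a unique $f$.

For $y\in H^1_\Iw(\VV_k)$ and $j\in\ZZ$, let $\exp^*_{n,j}(y)\in\Qp(\mu_{p^n})\otimes\mathbf D_{\rm dR}(\VV_k)$ be the dual exponential of the image of $y\otimes\bzeta^{-j}$ in $H^1(\Qp(\mu_{p^n}),\VV_k(-j))$. It lies in $\mathrm{Fil}^0$ when $0\leq j\leq k$. For fixed $n\geq1$, let $Z_b(s)$ be the analytic continuation of the operator $\sum_{m\equiv b\bmod p^n}T_m\,m^{-s}$ on cusp forms, where $T_\ell=U_\ell$ for $\ell\mid N$.

\begin{theorem}[Kato]\label{thm:kato}
The maps $\exp^*_{n,0}$, $n\geq 1$, are jointly injective on $H^1_\Iw(\VV_k)$. There is a Hecke equivariant map $\bz_k:\VV_k\to H^1_\Iw(\VV_k)$ with the following property. For every rational symbol $\phi=\phi_f^\epsilon$, all $n\geq1$ and $0\leq j\leq k$, the form $\exp^*_{n,j}(\bz_k\phi)$ is defined over $\QQ(\mu_{p^n})$, and
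\begin{equation}\label{eq:kato}
\exp^*_{n,j}(\bz_k\phi)=\frac{\pm1}{2\,(2\pi i)^{j+1}}\Big(Z_1(j+1)+\epsilon(-1)^jZ_{-1}(j+1)\Big)f .
\end{equation}
The sign depends only on $k$, $j$ and $\epsilon$.
\end{theorem}

\begin{proof}
We translate from \cite{Ka}. Kato's curve carries a point of order $N$ in place of $\mu_N$. The isogeny $\mathscr E\to\mathscr E/\mu_N$ identifies the two curves over $\QQ$, together with $T$ and $T^\circ$, and turns his operators $T'(m)$ into $T_m$ for $m$ prime to $Np$. His $(k,r)$ is our $(k+2,j+1)$. His period map becomes $f\mapsto\pm(2\pi i)^{k+1}\phi_f$, and his complex conjugation becomes $(-1)^k\iota$.

After enlarging $E$, the degeneracy maps give $\VV_k=\bigoplus_gV_g\otimes m_g$, compatibly with the Betti and de Rham realizations. Here $g$ runs over the newforms of level dividing $Np$, $V_g$ is two-dimensional and $m_g$ is a multiplicity space. By \cite[Theorem 12.5(1)]{Ka}, summed over the characters modulo $p^n$, there is a map $\bz_g:V_g\to H^1_\Iw(V_g)$ that satisfies \eqref{eq:kato} with $a_m(g)$ in place of $T_m$.

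Let $P_{g,\ell}$ be the Euler polynomial of $g$ at $\ell\mid N$. Then $P_{g,\ell}(X)(1-U_\ell X)^{-1}$ is a polynomial with coefficients in $\End(m_g)$, because the Dirichlet series of an oldform is $L(g,s)$ times a Dirichlet polynomial. Evaluate it at $X=\ell^{-1}\sigma_\ell^{-1}$. On $V_g\otimes m_g$, we define $\bz_k$ as $\bz_g\otimes1$ multiplied by these elements for all $\ell\mid N$. Note that they equal $1$ when $g$ is new at $N$.

Finally, $H^1_\Iw(V_g)$ is free of rank one over the Iwasawa algebra with $p$ inverted \cite[Theorem 12.4]{Ka}. Almost all twists of $L(g,1)$ by characters of $p$-power conductor are non-zero \cite[Theorem 13.5]{Ka}. This gives the injectivity, which also shows that $\bz_k$ is defined over the original field $E$.
\end{proof}

We fix the signs in \eqref{eq:kato} as in \cite{Ka}. Their values will not be needed.

\subsection{Big Beilinson--Kato elements}\label{ss:big}
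Put $H_\infty=H^1(Y_{\overline\QQ},\Zp[[T^\circ]])(1)$. This is a compact module with a continuous map to every $H_\cX$, equivariant for the Galois and Hecke actions. Its image $K$ generates $H_\cX$ over $R$. Indeed, Dirac distributions span a dense submodule of $\DD_h$, and submodules of $H_\cX$ are closed.

In this subsection only, we use Kato's uniformization of $Y(\CC)$. It differs from ours by an Atkin--Lehner involution at $N$, and it describes $\Gamma_p$ and $T^\circ$ in the same way. Let $\xi=a/B$ be a fraction in lowest terms with $B>0$ prime to $p$. By Poincar\'e duality, the path $\{\xi,\infty\}$ with coefficient $[(a,B)]$ defines a class
\[
\delta_\xi=\{\xi,\infty\}\otimes[(a,B)]\in H_\infty .
\]
We orient it so that $\mathrm{sp}_k(\delta_\xi)$ is the direct image on $Y$ of the class $\delta_{1,Np^2}(k+2,k+1,a(B))$ of \cite[\S5.5]{Ka}. Choose an integer $c>1$ with $c\equiv1\bmod 6BNp^2$, and put
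\[
s_\xi=\big(c^2-c\,\kappa_\cW(c)^{-1}\sigma_c\big)\big(c^2-c\,\sigma_c\big)\prod_{\ell\mid BN}\Big(1-\ell^{-1}T_\ell\,\sigma_\ell^{-1}+\ell^{-1}\kappa_\cW(\ell)\langle\ell\rangle\sigma_\ell^{-2}\Big),
\]
where $\langle\ell\rangle=0$ if $\ell\mid N$. All these operators preserve $K$, so $s_\xi$ is admissible.

\begin{proposition}\label{prop:big}
There is a class $\BK_\xi\in H^1(G,H_\infty[[\Gamma]])$ whose image in $H^1_\Iw(\VV_k)$ is $s_\xi\,\bz_k(\mathrm{sp}_k\delta_\xi)$ for every $k\geq0$. Here specialization is followed by projection to the cuspidal summand.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the set of primes dividing $BNp$. Consider the classes
\begin{equation}\label{eq:katoclass}
{}_{c,c}z^{(p)}_{1,Np^2,p^n}(k+2,1,k+1,a(B),\Sigma),\qquad n\geq1,
\end{equation}
of \cite[\S\S8.4, 8.9]{Ka}. They are constructed as follows. One takes the Chern classes of a norm compatible system of symbols of Siegel units in a tower of curves with full level structure $(e_1,e_2)$ at $p$. One multiplies them by $e_1^{\otimes k}\otimes\bzeta^{-1}$. One then pushes forward to $Y_1(Np^2)\otimes\QQ(\mu_{p^n})$ along $\tau\mapsto(\tau+a)/B$, and applies the Hochschild--Serre edge map.

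The isogeny in the push-forward has degree prime to $p$, and the image of $e_2$ generates $C$. So $e_1$ maps to $T^\circ$. We may therefore replace $e_1^{\otimes k}$, at each finite level, by the Dirac measure $[e_1]$. The resulting classes are still compatible, by the projection formula. Pushing forward to $Y$ and passing to the limit, we obtain a class $\BK_\xi$ that specializes to the direct images of \eqref{eq:katoclass}. It is unramified outside $Np$, being a universal norm in the cyclotomic tower \cite[Lemma 8.5]{Ka}.

By \cite[Theorems 5.6 and 9.7]{Ka}, the dual exponentials of \eqref{eq:katoclass} satisfy the formula that characterizes $\bz_k(\mathrm{sp}_k\delta_\xi)$ for $j=0$, with two changes. The Euler factors at $\Sigma$ are removed, and the component at a character $\chi$ modulo $p^n$ is multiplied by $(c^2-c^{1-k}\bar\chi(c))(c^2-c\bar\chi(c))$. On this component $\sigma_b$ acts by $\bar\chi(b)$, so these changes amount to applying $s_\xi$; compare \cite[Lemma 13.10]{Ka}. We conclude by the injectivity in Theorem~\ref{thm:kato}.
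\end{proof}

\begin{lemma}\label{lem:gen}
For every chart $\cX$, the $R$-span of the $\delta_\xi$ in $H_\cX$ contains the image of $M_\cX$.
\end{lemma}

\begin{proof}
The image of compactly supported cohomology in $(\Delta_0\otimes\DD_h)_{\Gamma_p}$ is the image of $H_1(\Gamma_p,\DD_h)$. It lies in the span of the classes $\{\infty,\gamma\infty\}\otimes\mu$ with $\gamma\in\Gamma_p$ and $\mu\in\DD_h$. By density it suffices to treat $\mu=[v]$ with $v=(a,B)$ and $\xi=a/B$ as above. In the coinvariants,
\[
\{\infty,\gamma\infty\}\otimes[v]=\{\xi,\gamma\infty\}\otimes[v]-\{\xi,\infty\}\otimes[v]=\{\gamma^{-1}\xi,\infty\}\otimes[\gamma^{-1}v]-\delta_\xi=\pm\delta_{\gamma^{-1}\xi}-\delta_\xi .\qedhere
\]
\end{proof}

\subsection{Normalized Beilinson--Kato elements}

\begin{proof}[Proof of Theorem~\ref{thmA}(i)]
Let $\cX\subset\cC^\circ$, so that $M=M_\cX=H_\cX$ and the results of \S\ref{sec:lin} apply.

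We first claim that $\BK_\xi=s_\xi y_\xi$ for a unique $y_\xi\in H^1_\Iw(M)$. By Lemma~\ref{lem:div}, this amounts to the vanishing of certain elements of the finite projective module $M[[\Gamma]]/s_\xi$, so it is an analytic property. On a classical chart these elements vanish at all large integers $k$. Indeed, $M_k$ is then a direct summand of $\VV_k$ cut out by a Hecke idempotent, and Proposition~\ref{prop:big} applies. The claim follows from Lemma~\ref{lem:cont}.

Next we claim that $\sum r_\xi\delta_\xi=0$, with $r_\xi\in\cO_\cX$, implies $\sum r_\xi y_\xi=0$. A class vanishes exactly when the values of its normalized cocycle vanish in $M[\Gamma/\Gamma']$ for all open subgroups $\Gamma'$. By flatness, the relations among the $\delta_\xi$ on a smaller chart are generated by those on $\cX$. So this property is analytic too. It holds on classical charts, because
\begin{equation}\label{eq:interp}
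\mathrm{sp}_k(y_\xi)=\bz_k(\mathrm{sp}_k\delta_\xi)
\end{equation}
and $\bz_k$ is Hecke equivariant. Note that \eqref{eq:interp} is valid for every integer $k\geq0$ in $\cW$, since $s_\xi$ is injective on $H^1_\Iw(\VV_k)$.

By Lemma~\ref{lem:gen}, the rule $\bz_\cX(\delta_\xi)=y_\xi$ now defines an $\cO_\cX$-linear map on all of $M$. It is compatible with restriction, and it interpolates the $\bz_k$ by \eqref{eq:interp}. Commuting with the $U_\ell$ for $\ell\mid N$ is an analytic property that holds on classical charts. So is agreeing with a second system as in the theorem. Both therefore hold everywhere.
\end{proof}

\section{\'Etale construction of $p$-adic $L$-functions}\label{sec:L}

\subsection{The reciprocity law}

\begin{proof}[Proof of Theorem~\ref{thmA}(ii)]
Fix $\epsilon$, drop the subscript $\cX$, and put $F(\Phi)=\eta(\bz(\Phi))$ for $\Phi\in M^\epsilon$. If $\psi(y)=y$, then $\psi\langle\varphi\eta,y\rangle=\langle\eta,y\rangle$. So Proposition~\ref{prop:period}(i) and \eqref{eq:Up} give
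\begin{equation}\label{eq:psi}
\psi F(U_p\Phi)=F(\Phi),\qquad \psi\Am(U_p\Phi)=\Am(\Phi).
\end{equation}
In Steps 1--3 we assume that $\cX$ is classical. Call an integer $k\in\cW$ \emph{large} if $k>2\nu$. Then $M_k\subset\VV_k$. The eigenvalues of $U_p$ on $M_k$ have valuation at most $\nu$ and complex absolute value at least $p^{k/2}$, so none of them lies in $p^\ZZ$.

\smallskip
\emph{Step 1: $F(\Phi)$ is a power series.}
The residue pairing identifies $\CR_E/\CR_E^+$ with the locally analytic functions on $\Zp$, and $\psi$ with $g(z)\mapsto g(pz)$; see \cite{Co}. Taylor expansion at $0$ shows that the non-zero eigenvalues of this operator are powers of $p$. By \eqref{eq:psi}, the polar part of $F$ intertwines $U_p^{-1}$ with $\psi$. It therefore vanishes at all large $k$, and so identically. Let $\lambda_\Phi$ be the distribution with Amice transform $F(\Phi)$, and put $\mu_\Phi=\Phi\{0,\infty\}$.

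\smallskip
\emph{Step 2: comparison in a large weight $k$.}
Let $\Phi\in M_k^\epsilon$ have image $\phi\in\VV_k$, let $0\le j\le k$, and put $\zeta=\zeta_{p^n}$. Recall that $\varphi^{-n}$ is the substitution $1+\pi\mapsto\zeta e^{t/p^n}$. For a de Rham representation $V$ and $y\in H^1_\Iw(\Qp,V)$, the formula of Cherbonnier--Colmez \cite[Th\'eor\`eme IV.2.1]{CC} reads
\[
p^{-n}\varphi^{-n}(y)=\sum_{i\in\ZZ}t^i\exp^*_{n,i}(y),\qquad n\gg0 .
\]
This formula also fixes our normalization of the map from $H^1_\Iw(\Qp,V)$ to $\Drig(V)^{\psi=1}$. By Proposition~\ref{prop:period}, the coefficient of $t^j$ in $\varphi^{-n}F(U_p^n\Phi)=\langle\eta,\varphi^{-n}\bz_k\phi\rangle$ is
\begin{equation}\label{eq:A}
\pm p^n\,a_1\big(\exp^*_{n,j}(\bz_k\phi)\big).
\end{equation}
By \eqref{eq:Up}, the coefficient of $t^j$ in $\varphi^{-n}\Am(U_p^n\Phi)$ is
\begin{equation}\label{eq:B}
\frac1{j!}\sum_{a=0}^{p^n-1}\zeta^a\,\phi\{-a/p^n,\infty\}\big((z+a/p^n)^j\big).
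\end{equation}

Both expressions are defined and linear on all of $\VV_k^\epsilon$, so we may compare them on a rational symbol $\phi=\phi_f^\epsilon$. Put $L_b=a_1(Z_b(j+1)f)$. This is the value at $s=j+1$ of $\sum_{m\equiv b}a_m(f)m^{-s}$. In the sense of analytic continuation,
\[
\frac1{j!}\int_{-a/p^n}^{i\infty}f(\tau)(\tau+a/p^n)^j\,d\tau=\sum_{m\geq1}\frac{a_m(f)\,\zeta^{-am}}{(-2\pi im)^{j+1}} .
\]
Hence \eqref{eq:B} takes the value $p^n(-2\pi i)^{-j-1}L_1$ on $\phi_f$, and the value $(-1)^jp^n(-2\pi i)^{-j-1}L_{-1}$ on $\iota\phi_f$. On $\phi$ it equals
\[
\frac{p^n}{2\,(-2\pi i)^{j+1}}\big(L_1+\epsilon(-1)^jL_{-1}\big).
\]
By \eqref{eq:kato}, this is \eqref{eq:A} up to a sign $e_{k,j}$ that is independent of $n$ and $\Phi$.

For a root of unity $\zeta$ of $p$-power order, put $D(\zeta,\Phi)=\int\zeta^zz^j\,d(\lambda_\Phi-e_{k,j}\mu_\Phi)$. Since $U_p$ is invertible, we have shown that $D(\zeta,\cdot)=0$ on $M^\epsilon_k$ when $\zeta$ has large order. By \eqref{eq:psi},
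\[
\sum_{\zeta'^p=\zeta}D(\zeta',U_p\Phi)=p^{j+1}D(\zeta,\Phi),
\]
so $D(\zeta,\cdot)=0$ for all $\zeta\neq1$. A non-trivial character $\chi$ of $\Zp^\times$ of finite order, extended by zero, is a linear combination of the functions $\zeta^z$ with $\zeta\ne1$. Therefore, in weight $k$,
\begin{equation}\label{eq:chi}
\int_{\Zp^\times}\chi(z)z^j\,d\lambda_\Phi=e_{k,j}\int_{\Zp^\times}\chi(z)z^j\,d\mu_\Phi .
\end{equation}

\smallskip
\emph{Step 3: passage to the family.}
For each $j\geq0$, choose a sign $e_j$ that equals $e_{k,j}$ for infinitely many large $k\geq j$. Then \eqref{eq:chi} holds in $R$, with the sign $e_j$, for all $\Phi\in M^\epsilon$ and all $\chi\neq1$. Next choose a sign $e$ and an infinite set $J$ of integers $j\geq0$, all congruent modulo $2(p-1)$, such that $e_j=e$ for $j\in J$.

For fixed $\chi$, the characters $\chi z^j$ with $j\in J$ form an infinite subset of an affinoid disc in $\WS$. They are thus Zariski dense in a component of $\WS$, and every component arises for some $\chi\ne1$. It follows that $\lambda_\Phi-e\mu_\Phi$ vanishes on $\Zp^\times$.

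Put $F_0=F-e\Am$. We have just seen that $F_0=\varphi\psi F_0$, so \eqref{eq:psi} gives $F_0(U_p\Phi)=\varphi F_0(\Phi)$. The eigenvalues of $\varphi$ on $\CR^+_E$ are powers of $p$, as one sees from the term of lowest degree. Hence $F_0$ vanishes at all large $k$, and $F=e\Am$ on $M^\epsilon$.

\smallskip
\emph{Step 4: arbitrary charts.}
Fix a component of $\WS$. For $e=\pm1$, the property that $F=e\Am$ on $M^\epsilon$ is analytic, since the Laurent coefficients of $F-e\Am$ lie in $\Hom_R(M^\epsilon,R)$. Let $Z_e$ be the part, over our component of $\WS$, of the set given by Lemma~\ref{lem:cont}(i). If $Z_1$ and $Z_{-1}$ were both non-empty, some classical chart would meet both, by Lemma~\ref{lem:cont}(ii). This contradicts Step 3.
\end{proof}

\subsection{Non-vanishing}
We need a fact about modular symbols. The passage to $\mathrm{SL}_2(\ZZ[1/p])$ in its proof is modelled on \cite{Da}. Kim and Sun \cite{KS} use this group for related non-vanishing questions on classical forms.

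\begin{proposition}\label{prop:nonvan}
Let $\kappa$ be any weight. Let $\Phi\in\Symb(\DD_\kappa)$ be an eigenvector of the diamond operators with $U_p\Phi=\alpha\Phi$, $\alpha\neq0$. If $L_p(\Phi)=0$, then $\Phi$ maps to zero in $H^1(\Gamma_p,\DD_\kappa)$.
\end{proposition}

\begin{proof}
Let $\widetilde\Gamma_0\supset\widetilde\Gamma_1$ be the subgroups of $\mathrm{SL}_2(\ZZ[1/p])$ given by the congruence conditions that define $\Gamma_0(N)$ and $\Gamma_1(N)$. For cusps $r,r'$ and $z\in\Zp$, call $(r,r';z)$ \emph{null} if $\Phi\{r,r'\}$ vanishes on a neighborhood of $z$.

\smallskip
\emph{Step 1: if $g\in\widetilde\Gamma_0$ and $z,gz\in\Zp$, then $(r,r';z)$ is null if and only if $(gr,gr';gz)$ is.}
This equivalence is clear for $g\in\Gamma_0(Np)$. It also holds for $g=\beta_a$: by \eqref{eq:Up}, the restriction of $\alpha\Phi\{\beta_ar,\beta_ar'\}$ to $a+p\Zp$ is $\beta_a\Phi\{r,r'\}$.

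Now let $g\in\widetilde\Gamma_0$ have bottom row $(c,d)$, and put $v=v_p(cz+d)$. For large $n$, let $\beta=\sm{p^n}{w}01$ and $\beta'=\sm{p^{n-2v}}{w'}01$ be the products of matrices $\beta_a$ such that $z\in\beta\Zp$ and $gz\in\beta'\Zp$. The matrix $\gamma=p^{-v}\beta'^{-1}g\beta\in\mathrm{SL}_2(\ZZ[1/p])$ has lower left entry in $Np\ZZ$, and its lower right entry is a $p$-adic unit. It maps $\beta^{-1}z\in\Zp$ into $\Zp$. As $\det\gamma=1$, it follows that $\gamma\in\Gamma_0(Np)$. This proves the claim.

\smallskip
\emph{Step 2: if $g\in\widetilde\Gamma_0$ and $z\in\Zp\smallsetminus\{g0,g\infty\}$, then $(g0,g\infty;z)$ is null.}
By hypothesis $(0,\infty;z)$ is null for $z\in\Zp^\times$. Using $\beta_0$, it is null for every non-zero $z\in\Zp$. Multiplying $g$ on the right by a diagonal matrix, we may assume that $g^{-1}z\in\Zp$. Now apply Step 1.

\smallskip
\emph{Step 3: the graph with edges $\{g0,g\infty\}$, $g\in\widetilde\Gamma_1$, is connected, and stays so when any one vertex is removed.}
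By Vaserstein's theorem \cite{Va} (see also \cite{Li}), $\widetilde\Gamma_1$ is generated by $\sm1{\ZZ[1/p]}01$ and $\sm10{N\ZZ[1/p]}1$. Each of these subgroups fixes an end of the edge $\{0,\infty\}$, so the graph is connected. The map $z\mapsto-1/(Nz)$ normalizes $\widetilde\Gamma_1$ and exchanges $0$ and $\infty$. So the graph is vertex-transitive, and it suffices to remove $\infty$.

The neighbors of $\infty$ are the elements of $\ZZ[1/p]$. Choose $m\geq1$ with $p^m\equiv1\bmod N$, and put $b=p^{-i}$ and $y=p^i(1-p^m)$. The matrices $\sm10y1$ and $\sm1{bp^{-m}}y{p^{-m}}$ lie in $\widetilde\Gamma_1$. They give a path $0,\,1/y,\,p^{-i}$ that avoids $\infty$. The translates of these paths, for all $i\geq0$, connect any two neighbors of $\infty$. This proves the claim.

\smallskip
Finally, let $\gamma\in\Gamma_p$ and $z\in\Zp$. Neither $\infty$ nor $\gamma\infty$ lies in $\Zp$, so by Step 3 they are joined by a path that avoids $z$. Each edge of this path is null at $z$ by Step 2. Hence $\Phi\{\infty,\gamma\infty\}$ vanishes near every point of $\Zp$ and is zero. The cocycle $\gamma\mapsto\Phi\{\infty,\gamma\infty\}$ represents the image of $\Phi$ in $H^1$.
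\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}(i)]
The sheaves $M^+$ and $M^-$ have closed supports containing all classical cuspidal points of small slope. So both are supported on all of $\cC^\circ$, and there are eigensymbols of both signs at $x$.

By Lemma~\ref{lem:noneis}, $M_\kappa$ injects into $H^1(\Gamma_p,\DD_\kappa)$. So Proposition~\ref{prop:nonvan} gives $L_p(\Phi)\neq0$ for every non-zero eigensymbol $\Phi\in M_\kappa^\epsilon$. By Theorem~\ref{thmA}(ii), $\Log_\eta(\bz(\Phi))\neq0$. The two signs give functions supported on characters of opposite parity, so the same holds for any non-zero eigensymbol. The kernel of $\bz$ on $M_\kappa$ is stable under the Hecke operators and contains no eigensymbol, even after extension of scalars. It is therefore zero.
\end{proof}

\subsection{Smooth points}

\begin{proof}[Proof of Theorem~\ref{thmB}(ii)]
For small $\cX$, the ring $\cO_\cX$ is a Dedekind domain. The modules $M^\pm$ and $\Hom_R(\cO_\cX,R)$ are torsion-free over it. They have rank one; for $M^\pm$ this follows from multiplicity one at the classical points of the component. So we may assume that they are free. Then $M^*$ is free of rank two, and $M^*/\mathfrak m_xM^*$ is the dual of $M_\kappa[\mathfrak m_x]$.

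Let $0\neq\Phi\in M_\kappa[\mathfrak m_x]$. The class $\bz(\Phi)$ is killed by $\mathfrak m_x$, so its normalized cocycle takes values in $M_\kappa[\mathfrak m_x][[\Gamma]]$. Since $\eta_\cX(\bz(\Phi))\neq0$ by part (i), the image of $\eta_\cX$ in $\Drig(M^*/\mathfrak m_xM^*)$ is non-zero. Hence there is a map $l:\Drig(M^*)\to\cO_\cX$, given by a Laurent coefficient of a linear form, such that $l(\eta_\cX)$ does not vanish at $x$. Shrinking $\cX$, we may assume that $l(\eta_\cX)$ is a unit.

Let $\eta\in\Drig(M^*)^\Gamma$. At a Zariski dense set of points of $\cX$, the determinant of $M^*$ has non-integral Sen weight. At such a point $\mathbf D_{\rm cris}$ has dimension at most one, so $l(\eta_\cX)\eta-l(\eta)\eta_\cX$ vanishes there. It is therefore zero, and $\eta_\cX$ is a basis of $\Drig(M^*)^\Gamma$.

It remains to pass to functions on $\cX$. Fix a generator $\mathfrak t$ of $\Hom_R(\cO_\cX,R)$. Every $R$-linear map $L:M^\pm\to\CH_R(\Gamma)$ has a unique $\cO_\cX$-linear lift $L^\cX:M^\pm\to\CH_{\cO_\cX}(\Gamma)$ with $\mathfrak t\circ L^\cX=L$. If $\cO_\cX=R[X]/(X^e-\varpi)$ with $\varpi\in R$, and $\mathfrak t$ is the coefficient of $X^{e-1}$, then
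\[
L^\cX(\Phi)=\sum_{i=0}^{e-1}L(X^i\Phi)\,X^{e-1-i}.
\]
This is how two-variable functions are defined in \cite[\S4.3]{Be1} and \cite[\S4]{BB1}. In particular $L_p^\cX(\Phi^\pm)=L_p(\cX,\Phi^\pm)$. If $\eta=u\,\eta_\cX$, then Theorem~\ref{thmA}(ii) gives $\Log_\eta(\bz(\Phi))=\pm L_p(u\Phi)$. Lifting this identity yields $(\Log_\eta\circ\bz)^\cX(\Phi^\pm)=\pm u\,L_p(\cX,\Phi^\pm)$.
\end{proof}

\appendix
\section{Eisenstein points}\label{app}

\subsection{Extension up to a cyclotomic factor}

\begin{proof}[Proof of Theorem~\ref{thmC}(i)]
The module $\overline H_\cX$ has no $R$-torsion, so it is projective. By Lemma~\ref{lem:gen}, the image of $\Phi$ in it is a finite sum $\sum r_\xi\delta_\xi$ with $r_\xi\in R$. Put
\[
s=\prod_\xi s_\xi,\qquad y=\sum_\xi r_\xi\Big(\prod_{\xi'\neq\xi}s_{\xi'}\Big)\BK_\xi\in H^1_\Iw(\overline H_\cX).
\]
By the construction of $\bz$, the class $y$ restricts to $s\,\bz(\Phi)$ on every chart in $\cX\cap\cC^\circ$. The element $s$ is admissible, so it is injective on each $\overline H_{\cX,\kappa}[[\Gamma]]$ by Lemma~\ref{lem:div}.

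The identity \eqref{eq:CH} holds on $\overline H_\cX$. So if no $\rho_x$ contains a character of $\Gamma$, then Lemma~\ref{lem:norm} applies to $\overline H_\cX$. Consider the values of the normalized cocycle of $y$ in the projective module $\overline H_\cX[[\Gamma]]/s$. They vanish over a non-empty open subset of $\cW$, hence everywhere. So $y$ is divisible by $s$.
\end{proof}

\subsection{A pole}

\begin{proof}[Proof of Theorem~\ref{thmC}(ii)]
For a cusp $a/c$ in lowest terms, put $b(a/c)=\lambda(c)\,(a,c)^k\in\Sym^kT$, where
\[
\lambda(c)=\lambda_1:=p^{k+1}-1\ \text{ if }p\mid c,\qquad \lambda(c)=\lambda_0:=p^{k+1}-p^k\ \text{ if }p\nmid c.
\]
Then $\phi\{r,r'\}=b(r')-b(r)$ is a boundary symbol of sign $+$ for $\Gamma_0(p)$, with $T_\ell\phi=(1+\ell^{k+1})\phi$ for $\ell\ne p$. From \eqref{eq:Up} and the identity $\lambda_0+(p-1)p^k\lambda_1=p^{k+1}\lambda_0$, we get $U_p\phi=p^{k+1}\phi$.

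As $k\neq0$, specialization from families of overconvergent symbols to classical symbols of weight $k$ is surjective on finite slope parts, by \cite[Theorem 3.10]{Be1} and \cite[Lemma 5.1]{PS}. The proofs use only that $\DD_k$ and $\DD_{-2-k}$ have no $\Gamma_p$-coinvariants, which holds for all $p$. So $\phi$ defines a point $x\in\cC$. Let $\cX$ be a chart of constant slope $k+1$ in which $x$ is the only point of weight $k$, and lift $\phi$ to $\Phi\in M_\cX^+$. Eisenstein components have slope zero, so $\cX$ contains only finitely many Eisenstein points.

Suppose that $\bz(\Phi)$ extends to $y\in H^1_\Iw(M_\cX)$. By Theorem~\ref{thmA}(ii), the identity
\[
\eta_\cX(U_p^ny)=\pm\Am(U_p^n\Phi)
\]
holds over a non-empty open subset of $\cW$, hence over $\cW$. We specialize it to weight $k$ and evaluate at $\pi=\zeta_{p^n}-1$ for large $n$.

The classical symbols in the generalized eigenspace of $x$ are all boundary symbols. So $M_{\cX,k}$ maps to zero in $H^1(\Gamma_p,\Sym^kT)\otimes E$, and $\theta(\eta_\cX)=0$ in weight $k$ by Proposition~\ref{prop:period}(ii). The value of the left side is therefore $\langle\theta(\eta_\cX),\theta\varphi^{-n}(y)\rangle=0$.

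By \eqref{eq:B} with $j=0$, the value of the right side is, up to sign,
\[
\sum_{a=0}^{p^n-1}\zeta_{p^n}^a\,\lambda(c_a)\,c_a^k=\lambda_0-p^k\lambda_1\neq0 ,
\]
where $c_a$ is the denominator of $a/p^n$. Here we used that the primitive $p^i$-th roots of unity sum to zero for $i\geq2$. This is a contradiction.
\end{proof}

\end{document}
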